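\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[inline]{enumitem}
\setlist[enumerate]{font=\normalfont}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\Orb}{\mathcal{O}}
\newcommand{\QCoh}{\mathbf{QCoh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\m}{\mathfrak{m}}
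\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\gr}{gr}

\title{Kolchin's theorem over a base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We prove that every flat affine group scheme of finite type with unipotent
  fibers over a noetherian ring $R$ embeds in a group of unitriangular matrices
  if and only if $R$ is regular of dimension at most two. This answers a
  question of Bragg, Hall and Mathur. We also show that
  \begin{enumerate*}
  \item in every positive characteristic, there is a smooth connected unipotent
    group scheme of relative dimension three over $\A^3$ that is not linear,
    even fpqc locally, so that its classifying stack is smooth with affine
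    diagonal but lacks the resolution property; and
  \item locally R-unipotent morphisms of algebraic stacks are closed under
    composition.
  \end{enumerate*}
\end{abstract}
\maketitle

\section{Introduction}
In 1948, Kolchin showed that a group of unipotent matrices over a field can be
put in triangular form \cite{Kolchin}. Write $\U_n\subseteq\GL_n$ for the group
of upper triangular matrices with ones on the diagonal. For group schemes, his
result reads as follows \cite[Thm.~XVII.3.5]{SGA3}.
\begin{theorem*}[Kolchin]
  Let $G$ be an algebraic group over a field $k$. If $G_{\bar k}$ is an iterated
  extension of subgroups of $\Ga$, then $G$ is a closed subgroup of $\U_{n,k}$
  for some $n$.
\end{theorem*}
Bragg, Hall and Mathur \cite{BHM} found that embeddings of this kind in families
produce vector bundles on algebraic stacks. For instance, over a quasi-compact
base with affine diagonal and the resolution property, a gerbe is a global
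quotient as soon as its automorphism groups embed in $\U_n$ locally for the fpqc
topology. They ask whether this hypothesis can be checked on fibers, that is,
whether Kolchin's theorem holds over a base, at least locally
\cite[\S1, \S5.4]{BHM}. The counterexamples that they give are either not
separated or not schemes. For affine groups they obtain a positive answer over
Pr\"ufer domains and for certain commutative groups
\cite[Ex.~5.21--5.23]{BHM}. Olander and Olsson prove a trigonalizable analogue
over regular bases of dimension one \cite{OO}.

In this paper, we determine exactly when the answer is positive for affine
groups.
\begin{maintheorem}\label{MT:kolchin}
  Let $R$ be a noetherian ring. The following are equivalent.
  \begin{enumerate}
  \item\label{MTI:reg} $R$ is regular of dimension at most two.
  \item\label{MTI:embed} Every flat affine $R$-group scheme $G$ of finite type
    with unipotent fibers admits a closed embedding $G\hookrightarrow\U_{n,R}$,
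    for some $n$, such that $\U_{n,R}/G$ is affine.
  \item\label{MTI:local} Every smooth affine $R$-group scheme with connected
    unipotent fibers admits a monomorphism to some $\U_n$, fpqc locally on
    $\Spec R$.
  \end{enumerate}
\end{maintheorem}
There is no restriction on the characteristic. Thus Kolchin's theorem holds over
$\mathbf{Z}[x]$ and $\mathbf{C}[x,y]$, and it fails, even locally, over
$\mathbf{Z}[x,y]$, over $\mathbf{C}[x,y,z]$ and over every singular affine curve.
Under \eqref{MTI:reg} it was known that $G$ is \emph{linear}, that is, that it
embeds in some $\GL_n$ (see \cite[Prop.~VI${}_{\mathrm B}$.13.2]{SGA3} and
\cite{Thomason}). This does not give \eqref{MTI:embed}, because over a surface
an invariant flag in the generic fiber of a representation need not extend to a
flag of subbundles. Other ways in which unipotent group schemes over a general
base differ from those over a field go back to Weisfeiler and Dolgachev
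\cite{WD}.

The counterexamples that we use for Theorem \ref{MT:kolchin} are linear. In
positive characteristic, linearity can fail too.
\begin{maintheorem}\label{MT:nonlinear}
  Let $q\geq 4$ be a power of a prime $p$, let $R=\F_p[x_1,x_2,x_3]$ and write
  $x=(x_1,x_2,x_3)$. The formula
  \[
    u*v=u+v+\det(x,u,v)^q\,x
  \]
  makes $\A^3_R$ a smooth $R$-group scheme $G$ with connected unipotent fibers.
  If $R'$ is a flat $R$-algebra, then every representation of $G_{R'}$ on a
  finite projective $R'$-module is trivial modulo $(x_1,x_2,x_3)$. In particular:
  \begin{enumerate}
  \item $G$ is not linear, even fpqc locally on $\A^3_{\F_p}$; and
  \item $BG$ is a smooth algebraic stack over $\F_p$, with affine diagonal and
    unipotent stabilizers, that is not a global quotient and does not have the
    resolution property.
  \end{enumerate}
\end{maintheorem}
The linearity of affine group schemes over a base is a problem from
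\cite[Rem.~XI.4.3]{SGA3}; see also \cite[Rem.~2.3.3]{Conrad}. Tori that are not
isotrivial are not linear \cite{Gille}, but they do not occur over regular rings
and they become linear \'etale locally. The second conclusion concerns Totaro's
question of whether smooth algebraic stacks with affine diagonal have the
resolution property \cite{Totaro}, which is recorded as open in
\cite[Ex.~2.14]{BHM}.

Our third result settles another problem from \cite[\S5.1]{BHM}, where the
stability of local unipotence under composition is left open, even for a gerbe
over a quasi-affine variety. The terminology is recalled in \S\ref{S:flags}.
\begin{maintheorem}\label{MT:composition}
  Let $X\xrightarrow{f}Y\xrightarrow{g}S$ be morphisms of algebraic stacks, with
  $g$ locally R-unipotent. If $f$ is locally unipotent (resp., locally
  R-unipotent), then so is $g\circ f$.
\end{maintheorem}
It is not enough for $g$ to be unipotent (Example \ref{E:composition}).

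To prove Theorem \ref{MT:kolchin} in dimension two, we map $G$ to the product $U$
of the targets of all of its unitriangular representations. This kills
$\mathrm{H}^1(G,\Orb(U))$, and over a ring of global dimension at most two that
vanishing forces $U$ to be flat over the spectrum of its $G$-invariant functions
(\S\ref{S:surfaces}). For the converse, we build a nilpotent algebra containing
two sets of elements, each of which forces the matrix entries of the other to be
small. An induction on the distance from the diagonal then shows that no
triangular representation is faithful on the closed fiber (\S\ref{S:algebras}).
Theorem \ref{MT:nonlinear} comes from comparing the degree of a matrix
coefficient with its order of vanishing along $x=0$ (\S\ref{S:nonlinear}).

Theorem \ref{MT:nonlinear} depends on the Frobenius, and we have not been able to
settle the following.
\begin{question}
  Is every smooth affine group scheme with unipotent fibers over a regular
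  $\mathbf{Q}$-algebra linear?
\end{question}

\section{Flags, unipotent morphisms, and unipotent groups}\label{S:flags}
We collect the definitions and results from \cite{BHM} that we need. Let
$f\colon X\to S$ be a morphism of algebraic stacks.
\begin{definition}
  A \emph{flag} on $X$ is a vector bundle $V$ with a filtration
  $0=V_0\subseteq\dots\subseteq V_n=V$ whose graded pieces are line bundles
  (a \emph{complete flag} in \cite{BHM}). It is \emph{$f$-graded} if these line
  bundles are pulled back from $S$, and \emph{trivially graded} if they are
  trivial.

  The morphism $f$ is \emph{unipotent} if there is an $f$-graded flag whose frame
  bundle is representable, quasi-compact and quasi-separated over $S$. It is
  \emph{R-unipotent} if there is one whose frame bundle is quasi-affine over $S$.
  It is \emph{locally (R-)unipotent} if it becomes (R-)unipotent over an fpqc
  covering of $S$.
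\end{definition}
Both $f$-graded and trivially graded flags are closed under duals, tensor
products and extensions. The frame bundle of $V$ is representable over $S$ exactly
when the relative stabilizers of $f$ act faithfully on the fibers of $V$. An
R-unipotent morphism is quasi-compact with affine diagonal.
\begin{theorem}[Bragg--Hall--Mathur]\label{T:BHM}
  Assume that $S$ is quasi-compact with affine diagonal.
  \begin{enumerate}
  \item\label{TI:BHM:gen} If $f$ is R-unipotent and $\mathbf{W}$ generates
    $\QCoh(S)$, then the sheaves $V\otimes f^*W$, with $V$ an $f$-graded flag and
    $W\in\mathbf{W}$, generate $\QCoh(X)$.
  \item\label{TI:BHM:affine} If $S$ is affine, then $f$ is R-unipotent if and only
    if $X$ is quasi-compact and quasi-separated with affine stabilizers and the
    trivially graded flags generate $\QCoh(X)$.
  \item\label{TI:BHM:local} If flags generate $\QCoh(S)$ and $f$ is locally
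    (R-)unipotent, then $f$ is (R-)unipotent.
  \end{enumerate}
\end{theorem}
\begin{proof}
  For \eqref{TI:BHM:gen} and \eqref{TI:BHM:affine}, combine \cite[Thm.~5.4]{BHM}
  with \cite[Rem.~2.9, Rem.~2.11, Prop.~4.6]{BHM}. Part \eqref{TI:BHM:local} is
  \cite[Thm.~5.5]{BHM}.
\end{proof}
\begin{remark}\label{R:groups}
  Let $G$ be a flat affine group scheme of finite presentation over a ring $R$. A
  trivially graded flag on $BG$ is, after a choice of basis, a homomorphism
  $G\to\U_{n,R}$. Hence $BG\to\Spec R$ is locally unipotent if and only if there
  are a faithfully flat $R$-algebra $R'$ and a monomorphism
  $G_{R'}\to\U_{n,R'}$. It is R-unipotent if $G$ is a closed subgroup of
  $\U_{n,R}$ with affine quotient \cite[Thm.~5.4]{BHM}.
\end{remark}
For an $R$-module $M$, we write $M^\vee=\Hom_R(M,R)$. Unadorned tensor products of
modules are taken over $R$.

\section{Regular rings of dimension two}\label{S:surfaces}
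We will use the fiberwise criterion for flatness for algebras that are not
noetherian, so we include the standard argument.
\begin{lemma}\label{L:fiberwise}
  Let $R$ be a noetherian ring and let $\Lambda\to A$ be a homomorphism of flat
  $R$-algebras. If $\Lambda\otimes\kappa\to A\otimes\kappa$ is faithfully flat for
  every residue field $\kappa$ of $R$, then $\Lambda\to A$ is faithfully flat.
\end{lemma}
\begin{proof}
  Surjectivity on spectra is clear. Call a $\Lambda$-module $N$ \emph{good} if
  $\Tor_i^\Lambda(A,N)=0$ for all $i>0$. If some module is not good, choose an
  ideal $\p\subseteq R$ that is maximal among those that kill such a module $N$.
  If $ab\in\p$ with $a,b\notin\p$, then $aN$ and $N/aN$ are good, and so is $N$.
  Hence $\p$ is prime; let $\kappa$ be its residue field. The kernel and cokernel
  of $N\to N\otimes\kappa$ are filtered unions of modules killed by larger
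  ideals, so they are good. Since $\Lambda$ and $A$ are $R$-flat,
  \[
    \Tor_i^\Lambda(A,N\otimes\kappa)=
    \Tor_i^{\Lambda\otimes\kappa}(A\otimes\kappa,N\otimes\kappa)=0\qquad(i>0).
  \]
  The long exact sequences now show that $N$ is good, a contradiction.
\end{proof}
The next result needs only the generic fiber to be unipotent. Its first step,
killing $\mathrm{H}^1$ by passing to all unipotent representations at once, is
familiar from the theory of unipotent fundamental groups \cite[Ch.~IV]{Nori}.
\begin{theorem}\label{T:surfaces}
  Let $R$ be a regular noetherian domain of dimension at most two, with fraction
  field $K$. Let $G$ be a flat affine $R$-group scheme of finite type such that
  $G_K$ is unipotent. Then there is a closed embedding $G\hookrightarrow\U_{n,R}$
  such that $\U_{n,R}/G$ is affine.
\end{theorem}
\begin{proof}
  Let $\Sigma$ be the set of all homomorphisms $\rho\colon G\to\U_{n_\rho,R}$.
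  For a finite subset $J\subseteq\Sigma$, put $U_J=\prod_{\rho\in J}\U_{n_\rho,R}$.
  Let $U=\varprojlim_JU_J$, so that there is a tautological homomorphism
  $G\to U$. Write $A=\Orb(U)$ and $C=\Orb(G)$. Let $G$ act on $A$ by right
  translation and set $\Lambda=A^G$.
  \begin{claim}\label{C:H1}
    $\mathrm{H}^1(G,A)=0$.
  \end{claim}
  \begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
    Give the $(i,j)$ coordinate of each factor of $U$ the degree $j-i$. Right
    translation changes a polynomial by terms of smaller degree. So $A$ is a
    filtered union of trivially graded flags $F$, namely the polynomials of
    bounded degree on the $U_J$. A class in $\mathrm{H}^1(G,A)$ therefore comes
    from the class $\xi\in\mathrm{H}^1(G,F)$ of an extension
    \[
      0\to F\to\widetilde F\to R\to 0.
    \]
    Now $\widetilde F$ is a trivially graded flag, so it is given by some
    $\rho\in\Sigma$ in a basis whose last vector $e$ lifts $1\in R$. The function
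    $u\mapsto u_\rho^{-1}e$ on $U$ is a $G$-invariant element of
    $A\otimes\widetilde F$ that lifts $1\in A$. Thus $\xi$ dies in
    $\mathrm{H}^1(G,A\otimes F)$. Multiplication $A\otimes F\to A$ is equivariant,
    so $\xi$ dies in $\mathrm{H}^1(G,A)$.
  \end{proof}
  \begin{claim}\label{C:flat}
    The inclusion $\Lambda\subseteq A$ is faithfully flat.
  \end{claim}
  \begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
    By Claim \ref{C:H1}, the Hochschild complex gives an exact sequence
    \[
      0\to\Lambda\to A\to A\otimes C\to A\otimes C\otimes C.
    \]
    Since $R$ has global dimension at most two, the kernel of a map of flat
    $R$-modules is flat. Hence $\Lambda$ and $A/\Lambda$ are flat. It follows
    that $\Lambda_k\to A_k$ is injective for every algebraically closed field $k$
    over $R$. By Lemma \ref{L:fiberwise}, it suffices to prove that this map is
    faithfully flat.

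    This is a special case of known results on coideal subalgebras
    \cite{Masuoka}, and has a short direct proof. Left and right translations
    commute, so $\Lambda$ is stable under left translation by $U$. Hence
    $\Lambda_k$ is a filtered union of finitely generated subalgebras $B$ that are
    stable under left translation, and each $B$ lies in some $\Orb(U_{J,k})$. The
    morphism $U_{J,k}\to\Spec B$ is equivariant and dominant, and $B$ is reduced.
    Orbits of unipotent groups on affine varieties are closed
    \cite[Prop.~4.10]{Borel}, so this morphism is surjective. It is then flat, by
    generic flatness and translation. Thus $A_k$ is faithfully flat over each $B$,
    and so over their union.
  \end{proof}
  \begin{claim}\label{C:codim1}
    If $\p\subseteq R$ is a prime of height at most one, then $A_\p\to C_\p$ is
    surjective.
  \end{claim}
  \begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
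    Every element of $C_\p$ lies in a finitely generated subcomodule $V$
    \cite[\S1.5]{Serre}. Since $R_\p$ is a field or a discrete valuation ring, $V$
    is free, and its elements are linear combinations of its matrix coefficients.
    As $G_K$ is unipotent, $V_K$ is a trivially graded flag. Intersecting its
    filtration with $V$ makes $V$ a trivially graded flag, so $V$ is given by a
    unitriangular matrix $(a_{ij})$ with $a_{ij}\in C_\p$. For a suitable
    $s\in R\setminus\p$, the conjugate matrix $(s^{j-i}a_{ij})$ has entries in $C$.
    It defines an element of $\Sigma$, because $C\otimes C$ is torsion free. Hence
    the $a_{ij}$ lie in the image of $A_\p$.
  \end{proof}
  The morphism $U\to\Spec\Lambda$ is equivariant for left translation. Let
  $G'=\Spec C'\subseteq U$ be the stabilizer of the image of the identity section.
  It is the fiber of $U\to\Spec\Lambda$ over this section, so it is $R$-flat by
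  Claim \ref{C:flat}. Also, $G\to U$ factors through $G'$.

  We have $G'_K=G_K$. Indeed, $G_K$ is a closed subgroup of $U_{J,K}$ for all
  large $J$, by Claim \ref{C:codim1}. By Chevalley's theorem
  \cite[Thm.~4.27]{Milne}, it is the stabilizer of a line in a representation of
  $U_{J,K}$. Having no nontrivial characters, it is the stabilizer of a vector
  $v$. The coordinates of $u\mapsto uv$ lie in $\Lambda_K$, so $G'_K$ maps into
  $G_K\subseteq U_{J,K}$ for all large $J$, as required.

  Since $C'$ is torsion free, $C'\to C$ is therefore injective. By Claim
  \ref{C:codim1}, it is bijective at all primes of height at most one. A flat
  module over a noetherian normal domain is the intersection of its localizations
  at these primes, so $C'=C$.

  Thus $G$ is a closed subgroup of $U$, and $U\to\Spec\Lambda$ is a $G$-torsor. As
  $G$ is of finite type, it is a closed subgroup of $U_J$ for all large $J$. The
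  quotients $U_J/G$ are algebraic spaces of finite presentation over $R$, with
  affine transition maps and affine limit $U/G=\Spec\Lambda$. Hence $U_J/G$ is
  affine for large $J$ \cite[Thm.~C]{Rydh}. Finally, embed $U_J$ block diagonally
  in $\U_{n,R}$. Then $\U_{n,R}=N\rtimes U_J$ for an affine group $N$, and
  $\U_{n,R}/G\simeq N\times_R U_J/G$ is affine.
\end{proof}
\begin{remark}
  The embedding in Theorem \ref{T:surfaces} cannot be prescribed. In
  characteristic $2$, Raynaud constructed a closed \'etale subgroup of $\Ga^2$
  over $\A^2$ whose quotient is not a scheme (see \cite[Ch.~X]{Raynaud} and
  \cite[Ex.~5.21]{BHM}).
\end{remark}

\section{Nilpotent algebras}\label{S:algebras}
In this section, $(R,\m)$ is a noetherian local ring. A \emph{nilpotent algebra}
is an associative $R$-algebra $H$ without unit that is finite free as an
$R$-module and satisfies $H^n=0$ for some $n$. Embeddings of nilpotent algebras in
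triangular matrices over auxiliary rings are a classical subject (e.g.,
\cite{Bergman}). Here the entries must lie in a flat commutative $R$-algebra, and
the embedding must remain injective on the closed fiber. We begin with the linear
algebra that obstructs this.

\subsection{Nilpotent families of matrices}
\begin{definition}\label{D:seed}
  A \emph{seed} is a linear map $N\colon Q\to\End(M)$, where $Q$ is a finitely
  generated $R$-module and $M\neq0$ is a finite free $R$-module, such that:
  \begin{enumerate}
  \item\label{DI:nil} for some $n$, every product of $n$ elements of $N(Q)$ is
    zero; and
  \item\label{DI:min} if $f\in M^\vee$ and the map $u\mapsto f\circ N(u)$ belongs
    to $\m\Hom_R(Q,M^\vee)$, then $f\in\m M^\vee$.
  \end{enumerate}
\end{definition}
Linear spaces of nilpotent matrices that are not simultaneously triangularizable
are well known. The first example below is one of these. Up to scalars, it is the
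action of three short root vectors on the seven-dimensional representation of
$\mathrm{G}_2$.
\begin{proposition}\label{P:seed}
  If $R$ is not a regular local ring of dimension at most two, then there is a
  seed over $R$.
\end{proposition}
\begin{proof}
  Either $\dim_{R/\m}\m/\m^2\geq3$, or $R$ is not regular and has dimension at
  most one. So there are three cases.

  \emph{Embedding dimension at least three.} Choose $x=(x_1,x_2,x_3)$ with entries
  in $\m$ that are linearly independent in $\m/\m^2$. Let $Q=R^3/Rx$ and
  $M=R\oplus R^3\oplus R^3$. Using the dot and cross products on $R^3$, set
  \[
    A(k)(t,a,b)=(k\cdot b,\;tk,\;k\times a)\quad(k\in R^3),\qquad
    N(u)=A(x\times u).
  \]
  Then $N$ is well defined on $Q$. If $k=x\times u$, then $k\cdot x=0$ and
  $k\times(x\times u')=(k\cdot u')x$. So $N(u)$ maps each term of the chain
  \begin{multline*}
    0\subseteq 0\oplus0\oplus Rx\subseteq 0\oplus(x\times R^3)\oplus Rx
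    \subseteq R\oplus(x\times R^3)\oplus Rx\\
    \subseteq R\oplus(x\times R^3)\oplus R^3\subseteq M
  \end{multline*}
  into the preceding one. This proves \eqref{DI:nil}.

  An element of $Q^\vee$ is a relation among the $x_i$, so it takes values in
  $\m$. If $f$ is as in \eqref{DI:min}, it follows that $f\circ N(u)\in\m^2M^\vee$
  for all $u$. Taking for $u$ the standard basis vectors gives
  \[
    x_i\,f\circ A(e_j)-x_j\,f\circ A(e_i)\in\m^2M^\vee\qquad(i\neq j).
  \]
  Hence $f\circ A(e_i)\in\m M^\vee$ for all $i$. The images of the $A(e_i)$ span
  $M$, so $f\in\m M^\vee$.

  In the two remaining cases we take $Q=\m$. Every linear map $\m\to R$ then has
  image in $\m$. Otherwise $\m=Rt\oplus\mathfrak{a}$ for a nonzerodivisor $t$, and
  $t\mathfrak{a}\subseteq Rt\cap\mathfrak{a}=0$, so that $R$ is a discrete
  valuation ring. Thus $\m^\vee=\End(\m)$. Since $\m\neq\m^2$, the identity does
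  not belong to $\m\cdot\m^\vee$.

  \emph{Dimension zero and not a field.} Take $M=R$ and let $N\colon\m\to R$ be the
  inclusion. Condition \eqref{DI:nil} holds because $\m$ is nilpotent, and we have
  just verified \eqref{DI:min}.

  \emph{Dimension one and not regular.} Since $\mathrm{H}^1_\m(R)\neq0$, the module
  $\m^\vee/R=\Ext^1_R(R/\m,R)$ is nonzero. By Nakayama's Lemma, there is a
  $\theta\in\m^\vee$ such that $1$ and $\theta$ are linearly independent in
  $\m^\vee/\m\cdot\m^\vee$. Take $M=R^2$ and
  \[
    N(u)=\begin{pmatrix}\theta(u)&-u\\ \theta^2(u)&-\theta(u)\end{pmatrix}.
  \]
  Linearity of $\theta$ gives $\theta^i(u)\theta^j(u')=\theta^{i+j}(uu')$, so
  $N(u)N(u')=0$. For $f=(f_1,f_2)$, the second component of $f\circ N$ is
  $-(f_1+f_2\theta)$. So \eqref{DI:min} follows from the choice of $\theta$.
\end{proof}

\subsection{Factoring relations}
The module $Q$ in a seed is not free, and condition \eqref{DI:min} is lost if we
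simply replace it by a free cover. We will restore it by making the relations of
$Q$ into long products. The following lemma does this without leaving the class of
nilpotent algebras. It uses the sandwich product on matrices \cite{Brown}.
\begin{lemma}\label{L:factor}
  Let $H$ be a nilpotent algebra, $M$ a finite free $R$-module,
  $\rho\colon H\to\End(M)$ a homomorphism and $w\in\ker\rho$. Then there are a
  nilpotent algebra $H'\supseteq H$, an extension $\rho'\colon H'\to\End(M)$ of
  $\rho$, and linear maps $\alpha\colon M\to\ker\rho'$ and
  $\beta\colon M^\vee\to\ker\rho'$ such that
  \[
    h\,\alpha(m)=\alpha(\rho(h)m)\quad\text{and}\quad\beta(f)\,\alpha(m)=f(m)\,w
  \]
  for all $h\in H$, $m\in M$ and $f\in M^\vee$. Moreover, $H\to H'$ and
  $\alpha\colon M\to H'$ are split injections of $R$-modules.
\end{lemma}
\begin{proof}
  Let $T=R\oplus H$ be the algebra obtained by adjoining a unit. Identify $M$ with
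  $R^r$ and let $D=\Mat_{r+1}(T)$, with rows and columns indexed by $0,\dots,r$.
  View $E=\End(M)=\Mat_r(R)$ as the subalgebra of $D$ of matrices with entries in
  $R$ whose zeroth row and column vanish. The diagonal matrix
  $d=\mathrm{diag}(1,w,\dots,w)$ commutes with $E$. It follows that
  \[
    (e,a)(e',b)=(ee',\;eb+ae'+adb)
  \]
  is an associative product on $E\oplus D$. The $(0,0)$ entry of $eb+ae'+adb$ is
  $a_{00}b_{00}+\sum_{i\geq1}a_{0i}wb_{i0}$. Since $\rho(TwT)=0$, the free submodule
  \[
    H'=\{(e,a)\,:\,a_{00}\in H,\ e=\rho(a_{00})\}
  \]
  is a subalgebra, and $(e,a)\mapsto a_{00}$ defines a homomorphism
  $H'\to H/TwT$.

  The kernel of this homomorphism consists of the $(0,a)$ with $a_{00}\in TwT$. For
  such an $a$, all entries of $dad$ lie in $H$. So a product
  $a_1(da_2d)a_3\cdots(da_{2n}d)a_{2n+1}$ of $2n+1$ elements of the kernel has
  entries in $H^n$. Hence the kernel is nilpotent, and therefore so is $H'$.

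  Embed $H$ in $H'$ by $h\mapsto(\rho(h),\mathrm{diag}(h,0,\dots,0))$ and let
  $\rho'(e,a)=e$. Let $\alpha(m)=(0,a)$, where $a_{i0}=m_i$ for $i\geq1$ and all
  other entries vanish. Let $\beta(f)=(0,b)$, where $b_{0i}=f_i$ for $i\geq1$ and
  all other entries vanish. The stated identities follow from the formula for the
  product, and the splittings are given by matrix entries.
\end{proof}

\subsection{Groups with no faithful flag}
Let $L$ be a nilpotent algebra. The functor $B\mapsto 1+L\otimes B$ on commutative
$R$-algebras is a smooth affine group scheme, which we denote by $1+L$. Its
underlying scheme is an affine space, its fibers are unipotent, and its Lie algebra
is $L$ with the commutator bracket. It acts faithfully on $R\oplus L$ by left
multiplication, so it is linear.
\begin{theorem}\label{T:noflag}
  If $R$ is not a regular local ring of dimension at most two, then there are a
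  nilpotent algebra $L$ and an element $z\in L\setminus\m L$ with the following
  property. For every flat $R$-algebra $R'$ and every homomorphism of Lie algebras
  $\tau\colon L\otimes R'\to\operatorname{Lie}\U_{n,R'}$, we have
  $\tau(z)\equiv0\pmod{\m R'}$.

  In particular, if $R'$ is faithfully flat, then there is no monomorphism
  $(1+L)_{R'}\to\U_{n,R'}$.
\end{theorem}
\begin{proof}
  Let $N\colon Q\to\End(M)$ be a seed (Proposition \ref{P:seed}). Write $Q$ as the
  quotient of a finite free module $V$ by elements $w_1,\dots,w_s$. Then $Q^\vee$
  is the kernel of the map $V^\vee\to R^s$ given by evaluation at the $w_i$. By the
  Artin--Rees Lemma, we may first choose $c\geq1$, and then $\ell\geq1$, such that
  \begin{gather}
    Q^\vee\cap\m^cV^\vee\subseteq\m Q^\vee,\label{eq:AR1}\\
    \{\phi\in V^\vee:\phi(w_i)\in\m^\ell\text{ for all }i\}
    \subseteq Q^\vee+\m^cV^\vee.\label{eq:AR2}
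  \end{gather}

  We first construct $L$. Let $H=\bigoplus_{j\geq1}V^{\otimes j}/
  \bigoplus_{j>t}V^{\otimes j}$, with $t\geq1$ so large that $N$ extends to a
  homomorphism $\rho\colon H\to\End(M)$. Then $w_i\in\ker\rho$. Fix $m_0\in M$ and
  $f_0\in M^\vee$ with $f_0(m_0)=1$. Applying Lemma \ref{L:factor} to $w_i$ writes
  it as $\beta(f_0)\alpha(m_0)$ in a larger algebra. Since $\beta(f_0)$ lies in the
  kernel of the extended representation, we may apply the lemma to it in turn. Do
  this $\ell$ times for each $i$. We obtain a nilpotent algebra $I\supseteq H$,
  split injections $\alpha_{i,j}\colon M\to I$ and elements $y_i\in I$ such that
  \begin{gather}
    w_i=y_i\,\alpha_{i,\ell}(m_0)\cdots\alpha_{i,1}(m_0),\label{eq:rel1}\\
    u\,\alpha_{i,j}(m)=\alpha_{i,j}(N(u)m)\qquad(u\in V,\ m\in M).\label{eq:rel2}
  \end{gather}
  We may assume that $s\geq1$. Let $L=\Mat_3(I)$, write $\varepsilon_{\mu\nu}$ for
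  the matrix units, and take $z=\varepsilon_{12}\alpha_{1,1}(m_0)$. Then
  $z\notin\m L$.

  Now let $R'$ and $\tau$ be as in the statement. For $d\geq0$, let
  $\Phi_d\subseteq\Hom_R(I,R')$ be the $R'$-submodule generated by the functionals
  \[
    a\mapsto\tau(\varepsilon_{\mu\nu}a)_{kl}\qquad(\mu\neq\nu,\quad 0<l-k\leq d).
  \]
  In particular, $\Phi_0=0$. If $\lambda,\mu,\nu$ are distinct, then
  $\varepsilon_{\mu\nu}ab=[\varepsilon_{\mu\lambda}a,\varepsilon_{\lambda\nu}b]$.
  Since $\tau$ takes strictly upper triangular values, for each $d\geq1$ and
  $\phi\in\Phi_d$ there is an identity
  \begin{equation}\label{eq:coproduct}
    \phi(ab)=\sum_k\phi'_k(a)\,\phi''_k(b)\quad(a,b\in I),
    \qquad\text{with }\phi'_k,\phi''_k\in\Phi_{d-1}.
  \end{equation}
  The assertion about $\tau(z)$ is contained in the following claim.
  \begin{claim}\label{C:loop}
    Every $\phi\in\Phi_d$ satisfies:
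    \begin{enumerate}[label=(\alph*)]
    \item\label{CI:V} $\phi|_V\in(Q^\vee+\m^cV^\vee)\otimes R'$; and
    \item\label{CI:M} $\phi\circ\alpha_{i,j}\in\m M^\vee\otimes R'$ for all $i$, $j$.
    \end{enumerate}
  \end{claim}
  \begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
    Flat base change commutes with finite intersections and preimages of
    submodules. So \eqref{eq:AR1}, \eqref{eq:AR2} and Definition
    \ref{D:seed}\eqref{DI:min} remain true after tensoring with $R'$. We argue by
    induction on $d$, the case $d=0$ being trivial.

    Apply \eqref{eq:coproduct} repeatedly to \eqref{eq:rel1}. This writes
    $\phi(w_i)$ as a sum of products, each of which has $\ell$ factors of the form
    $\psi(\alpha_{i,j}(m_0))$ with $\psi\in\Phi_{d-1}$. By induction these factors
    lie in $\m R'$, so $\phi(w_i)\in\m^\ell R'$. Now \eqref{eq:AR2} gives
    \ref{CI:V}.

    Let $f=\phi\circ\alpha_{i,j}$. By \eqref{eq:rel2} and \eqref{eq:coproduct},
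    \[
      f(N(u)m)=\sum_k\phi'_k(u)\,\phi''_k(\alpha_{i,j}(m))\qquad(u\in V,\ m\in M).
    \]
    View both sides as elements of $V^\vee\otimes M^\vee\otimes R'$. The left side
    lies in $Q^\vee\otimes M^\vee\otimes R'$. By induction, the right side lies in
    $(\m Q^\vee+\m^cV^\vee)\otimes M^\vee\otimes R'$. By \eqref{eq:AR1}, both lie in
    $\m Q^\vee\otimes M^\vee\otimes R'$. Now Definition \ref{D:seed}\eqref{DI:min}
    gives \ref{CI:M}.
  \end{proof}
  Finally, a monomorphism $(1+L)_{R'}\to\U_{n,R'}$ would induce an injection of Lie
  algebras over $R'/\m R'$. If $R'$ is faithfully flat, then $z$ is a nonzero element
  of its kernel.
\end{proof}
\begin{remark}
  The obstruction involves only the Lie algebra. If $R$ is an $\F_p$-algebra, the
  Frobenius kernel of $1+L$ is therefore a \emph{finite} flat group scheme with
  unipotent fibers that does not embed in any $\U_n$, even fpqc locally.
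\end{remark}

\section{A unipotent group that is not linear}\label{S:nonlinear}
In this section $X$, $s$, $u$ and $v$ denote triples of variables. We need the
following elementary estimate.
\begin{lemma}\label{L:degree}
  Let $B$ be a ring. Let $F\in B[X,s]$ be nonzero and homogeneous of degree $a$ in
  $X$ and of degree $b$ in $s$. Then $F(X,s+TX)$ has degree at least $b-a$ in the
  variable $T$.
\end{lemma}
\begin{proof}
  Let $\delta$ be this degree; then $\delta\leq b$. The polynomial
  $F(X,X+\epsilon s)=\epsilon^bF(X,s+\epsilon^{-1}X)$ is divisible by
  $\epsilon^{b-\delta}$. Substituting $X-\epsilon s$ for $X$, we see that
  $F(X-\epsilon s,X)$ is too. But the coefficient of $\epsilon^a$ in this last
  polynomial is $\pm F(s,X)\neq0$. Hence $b-\delta\leq a$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{MT:nonlinear}]
  The function $\det(x,u,v)^q$ is additive in $u$ and in $v$, and is unchanged when
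  a multiple of $x$ is added to either of them. Hence $*$ is associative, with
  identity $0$ and inverse $u\mapsto-u$. The fiber of $G$ at $x=0$ is $\Ga^3$. Every
  other fiber is a central extension of $\Ga^2$ by the copy of $\Ga$ spanned by $x$.

  Let $R'$ be a flat $R$-algebra, $I=(x_1,x_2,x_3)R'$ and $B=R'/I$. By flatness,
  $\gr_IR'=B[X]$, where $X_i$ is the class of $x_i$. After adding a trivial
  representation, we may assume that the given representation is on a free module.
  It is then a matrix $f(u)$ with entries in $R'[u]$ such that $f(0)=1$ and
  \begin{equation}\label{eq:hom}
    f(u*v)=f(u)f(v).
  \end{equation}

  Consider a polynomial ring $P$ over $R'$ whose variables have been assigned
  positive degrees. Say that a polynomial has \emph{weight at most $e$} if, for
  every $d>e$, the coefficients of its monomials of degree $d$ lie in $I^{d-e}$. This
  defines an increasing multiplicative filtration on $P$. Its associated graded ring
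  is the polynomial ring over $B[X]$ in the same variables, where each $X_i$ has
  weight $-1$. We give all of $s_i$, $u_i$ and $v_i$ the degree $1$. It suffices to
  prove that every entry of $f$ has weight at most $0$, since then
  $f\equiv f(0)=1\pmod I$.

  Suppose instead that the largest weight of an entry is $e\geq1$, and let $F$ be an
  entry of this weight. Its leading form $\overline F\in B[X,s]$ is a nonzero sum of
  components of bidegree $(a,a+e)$, for various $a\geq0$. Write
  \[
    F(s+Tx)=\sum_jF_j(s)\,T^j.
  \]
  Then $F_j$ has weight at most $e-2j$, and its class in weight $e-2j$ is the
  coefficient of $T^j$ in $\overline F(X,s+TX)$. Different components of
  $\overline F$ contribute to this coefficient in different bidegrees. So Lemma
  \ref{L:degree} provides a $\delta\geq e$ such that $F_\delta$ has weight exactly
  $e-2\delta$. Give $T$ the degree $q$. Then the weight of $F(s+Tx)\in R'[s,T]$ is at
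  least
  \[
    e-2\delta+q\delta\geq(q-1)e.
  \]

  Now consider the substitution
  \[
    R'[s,T]\to R'[u,v],\qquad s\mapsto u+v,\quad T\mapsto\det(x,u,v)^q.
  \]
  It respects the filtrations, because $\det(x,u,v)$ has weight $2-1=1$. It is
  injective on associated graded rings. Indeed, in the coordinates $u$ and $s=u+v$,
  the induced map $B[X,s,T]\to B[X,s,u]$ sends $T$ to $\det(X,u,s)^q$. This is a
  polynomial of degree $q$ in $u_1$ whose leading coefficient
  $\pm(X_2s_3-X_3s_2)^q$ is a nonzerodivisor. So the substitution preserves weights,
  and $F(u*v)$ has weight at least $(q-1)e$. By \eqref{eq:hom}, it has weight at most
  $2e$. As $q\geq4$, this is a contradiction.

  If $R'$ is faithfully flat, then $B\neq0$, so $G_{R'}$ has no faithful
  representation. In particular, $BG$ has no vector bundle on which its stabilizers
  act faithfully, so it is not a global quotient. Since its stabilizers are affine,
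  it does not have the resolution property \cite[Thm.~1.1]{Totaro}. It is smooth with
  affine diagonal because $G$ is smooth and affine over $\A^3_{\F_p}$.
\end{proof}
\begin{remark}
  Theorem \ref{MT:nonlinear} contradicts the assertion in the preprint
  \cite[Thm.~4.1]{BR} that $BG$ has the resolution property whenever $\Orb(G)$ is a
  free module. The argument there defines a coaction on a finite free module by
  restricting the structure constants of $\Orb(G)$ to a finite set of indices, and
  this restriction need not be coassociative.
\end{remark}

\section{Compositions of unipotent morphisms}\label{S:composition}
In Theorem \ref{MT:composition}, the graded pieces of an $f$-graded flag are line
bundles on $Y$, and these need not come from $S$. The following lemma removes them.
\begin{lemma}\label{L:untwist}
  Let $f\colon X\to Y$ be a morphism of algebraic stacks. Assume that $Y$ is
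  quasi-compact and that the trivially graded flags generate $\QCoh(Y)$. Then every
  $f$-graded flag on $X$ is a subbundle of a trivially graded flag, and is also a
  quotient of one.
\end{lemma}
\begin{proof}
  By duality, it suffices to prove the first assertion. Let $V$ be a flag with graded
  pieces $f^*L_1,\dots,f^*L_n$. Let $H$ be the group over $Y$ of automorphisms
  $1+(a_{ij})_{i<j}$ of $\bigoplus_iL_i$, where $a_{ij}\colon L_j\to L_i$. Then $V$ is
  the twist of $\bigoplus_if^*L_i$ by an $H$-torsor $P$ on $X$ \cite[Ex.~4.2]{BHM}.

  Put $L_{n+1}=\Orb_Y$. Every line bundle on $Y$ is a quotient of a trivially graded
  flag. Dualizing, we may choose trivially graded flags $F_i$ on $Y$ and inclusions
  of subbundles $c_i\colon L_i\otimes L_{i+1}^{-1}\to F_i$, for $1\leq i\leq n$. Let
  $E_i=F_i\otimes\dots\otimes F_n$ and $E_{n+1}=\Orb_Y$. For $i<j$, the tensor
  product $c_i\otimes\dots\otimes c_{j-1}$ defines a map
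  \[
    c_{ij}\colon\mathcal{H}om(L_j,L_i)\to F_i\otimes\dots\otimes F_{j-1}
    \to\mathcal{H}om(E_j,E_i),
  \]
  and $c_{ik}(ab)=c_{ij}(a)c_{jk}(b)$ for $i<j<k$. Hence
  $1+(a_{ij})\mapsto1+(c_{ij}(a_{ij}))$ is a representation of $H$ on
  $\bigoplus_{i\leq n}E_i$. The case $k=n+1$ of the same identity shows that the
  inclusion of subbundles
  \[
    \bigoplus_{i\leq n}c_{i,n+1}\colon\bigoplus_{i\leq n}L_i\to\bigoplus_{i\leq n}E_i
  \]
  is $H$-equivariant. Twisting by $P$, we find that $V$ is a subbundle of an iterated
  extension of the $f^*E_i$. This extension is a trivially graded flag.
\end{proof}
\begin{proof}[Proof of Theorem \ref{MT:composition}]
  The question is fpqc local on $S$, so we may assume that $S$ is affine and that $Y$
  carries a trivially graded flag $W$ with quasi-affine frame bundle. Then $Y$ is
  quasi-compact with affine diagonal, and the trivially graded flags generate
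  $\QCoh(Y)$ (Theorem \ref{T:BHM}\eqref{TI:BHM:affine}). By Theorem
  \ref{T:BHM}\eqref{TI:BHM:local}, $f$ is unipotent (resp., R-unipotent). In
  particular, $X$ is quasi-compact and quasi-separated.

  Let $V$ be an $f$-graded flag on which the relative stabilizers of $f$ act
  faithfully. By Lemma \ref{L:untwist}, it is a subbundle of a trivially graded flag
  $V'$. The stabilizers of $X$ act faithfully on the trivially graded flag
  $V'\oplus f^*W$. So they are affine, and $g\circ f$ is unipotent.

  If $f$ is R-unipotent, then the $f$-graded flags generate $\QCoh(X)$ by Theorem
  \ref{T:BHM}\eqref{TI:BHM:gen}. By Lemma \ref{L:untwist}, so do the trivially graded
  flags. Now apply Theorem \ref{T:BHM}\eqref{TI:BHM:affine}.
\end{proof}
The next example is a variant of \cite[Ex.~5.6]{BHM}.
\begin{example}\label{E:composition}
  Let $S=\Spec k$ for a field $k$, let $Y=\mathbf{P}^1_k$ and let $X=BL$, where $L$ is
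  the total space of $\Orb(1)$, viewed as a group over $Y$. Then $X\to Y$ is
  R-unipotent. Also, $Y\to S$ is unipotent, since it is representable. As
  $\mathrm{H}^1(Y,\Orb_Y)=0$, a trivially graded flag on $X$ is given by a
  homomorphism $L\to\U_{n,Y}$. It is trivial, because all regular functions on $L$ are
  constant. So $X\to S$ is not unipotent. By Theorem \ref{T:BHM}\eqref{TI:BHM:local},
  it is not locally unipotent either.
\end{example}

\section{Applications}
\subsection{Kolchin's theorem}
\begin{proof}[Proof of Theorem \ref{MT:kolchin}]
  For \eqref{MTI:reg}$\Rightarrow$\eqref{MTI:embed}, apply Theorem \ref{T:surfaces} on
  each connected component of $\Spec R$, and increase $n$ so that it is the same on
  all of them. The implication \eqref{MTI:embed}$\Rightarrow$\eqref{MTI:local} is
  clear.

  Suppose that \eqref{MTI:reg} fails. Then some localization $R_\p$ is not a regular
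  local ring of dimension at most two. Let $L$ be the nilpotent $R_\p$-algebra of
  Theorem \ref{T:noflag}. Multiplying its structure constants by an element of
  $R\setminus\p$ does not change its isomorphism class. Associativity and nilpotence
  are expressed by finitely many homogeneous equations of positive degree in these
  constants. So after such a rescaling the constants lift to $R$, and define a
  nilpotent algebra $L_0$ that is finite free over $R$, with
  $L_0\otimes R_\p\simeq L$. By Theorem \ref{T:noflag}, the group $1+L_0$ violates
  \eqref{MTI:local}.
\end{proof}

\subsection{Gerbes over surfaces}
\begin{corollary}\label{C:gerbes}
  Let $S$ be a regular noetherian scheme of dimension at most two. Let
  $f\colon X\to S$ be a gerbe with affine diagonal whose stabilizers over the generic
  points of $S$ are unipotent. Then $f$ is locally R-unipotent. If $S$ has affine
  diagonal, then $f$ is R-unipotent.
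\end{corollary}
\begin{proof}
  A gerbe is smooth, so \'etale locally on $S$ we have $X\simeq BG$, where $G$ is flat,
  affine and of finite type. The first assertion now follows from Theorem
  \ref{T:surfaces} and Remark \ref{R:groups}. If $S$ has affine diagonal, then it has
  an ample family of line bundles \cite[Ex.~2.13]{BHM}, so Theorem
  \ref{T:BHM}\eqref{TI:BHM:local} applies.
\end{proof}
In particular, the six notions of unipotence in \cite[Def.~5.9]{BHM} all agree for
affine groups over a regular noetherian scheme of dimension at most two with affine
diagonal.

\subsection{Faithful moduli spaces}
Following Alper, a quasi-compact and quasi-separated morphism $f\colon X\to S$ is a
\emph{faithful moduli space} if $f_*\Orb_X=\Orb_S$ and $f_*$ kills no nonzero
quasi-coherent sheaf \cite[Def.~7.2]{BHM}. Locally R-unipotent gerbes are examples
\cite[Prop.~7.1]{BHM}. The converse fails, even for gerbes with smooth affine
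stabilizers.
\begin{corollary}
  Let $G\to\A^3_{\F_p}$ be the group of Theorem \ref{MT:nonlinear}. Then
  $BG\to\A^3_{\F_p}$ is a faithful moduli space and remains one after every base
  change, but it is not a global quotient, even fpqc locally on the base.
\end{corollary}
\begin{proof}
  We must show that every nonzero representation $M$ of $G_{R'}$ has a nonzero
  invariant, for every $R$-algebra $R'$. Let $C^+\subseteq\Orb(G)$ be the augmentation
  ideal, which is a free $R$-module. Since the generic fiber of $G$ is unipotent, each
  element of $C^+$ is killed by an iterate of the reduced comultiplication. The same is
  then true of $C^+\otimes R'$. So if $m\in M$ is nonzero, its images under the
  iterates of the reduced coaction $M\to M\otimes C^+$ eventually vanish. The last
  nonzero one lies in $M^G\otimes(C^+)^{\otimes j}$ for some $j\geq0$, and so
  $M^G\neq0$. The final assertion is part of Theorem \ref{MT:nonlinear}.
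\end{proof}

\end{document}
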